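\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\B}{\mathrm B}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Graph approximation with bounded additive error\\ for manifolds of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

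\begin{document}
\maketitle

\begin{abstract}
Consider a complete Riemannian manifold of dimension $n\ge2$ with nonnegative sectional curvature, in which balls of radius $r$, up to the diameter, have volume at least $\theta r^n$. We prove that its distance agrees up to an additive constant with the path distance of an unweighted graph of bounded degree. The constant and the degree depend only on $n$ and $\theta$. No symmetry, upper curvature bound or injectivity radius bound is needed. The theorem applies to every open manifold with nonnegative curvature and Euclidean volume growth, and uniformly to smooth convex hypersurfaces of bounded eccentricity. Its flat case provides a graph on $\Z^n$ whose distance is Euclidean up to a bounded error.
\end{abstract}

\section{Introduction}

\subsection{Framework}

\subsubsection{Approximation of metric spaces by graphs}
Given a connected graph $G$, let $d_G(u,v)$ be the least number of edges in a path from $u$ to $v$. We say that a metric space $(X,d_X)$ is \emph{$K$-approximable} if there exist a graph $G$ with degrees at most $K$ and a map $\pi:V(G)\to X$ with $K$-dense image, such that
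\begin{equation}\label{eq:approx}
 \bigl|d_G(u,v)-d_X(\pi(u),\pi(v))\bigr|\le K\qquad\text{for all }u,v\in V(G).
\end{equation}
The error in \eqref{eq:approx} is purely additive, which makes it much more demanding than a quasi-isometry.

The problem is already difficult for the Euclidean plane. Benjamini, Erd\H os, Kleiner, Kozma, Pach and Schramm asked whether some graph on $\Z^2$ reproduces the Euclidean distance up to a constant (see \cite{PPS90,Ben13,PT26}). Pach, Pollack and Spencer \cite{PPS90} obtained an error $\eps R$ at large distance $R$, for any given $\eps>0$, and Radin and Sadun \cite{RS96} obtained $o(R)$. The best bound we know in the literature is $o(R^{5/6})$, proved in 2026 by Pach and Tardos \cite{PT26}, who list the question as open.

Burago and Ivanov \cite{BI15} studied the weaker notion in which edges may have real lengths between two positive constants. They showed that the Euclidean plane and Gromov hyperbolic geodesic spaces of bounded geometry are approximable in that sense. They raised the problem of deciding which other manifolds are.

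\subsubsection{Aim of the paper}
The planar construction of \cite{BI15} relies on the translations of $\R^2$. We show that two inequalities suffice instead. Throughout the paper, $M$ is a complete connected Riemannian manifold without boundary, of dimension $n\ge2$, such that
\begin{equation}\label{ass:curv}\tag{Curv}
 \text{all sectional curvatures of $M$ are nonnegative,}
\end{equation}
and, for some $\theta>0$,
\begin{equation}\label{ass:vol}\tag{Vol}
 \vol\B(x,r)\ge\theta r^n\qquad\text{for all $x\in M$ and all real $0<r\le\diam M$.}
\end{equation}
The curvature of such a manifold may concentrate at many places and on infinitely many scales.

\subsection{Main theorems}

\begin{Theorem}\label{thm:main}
Assume \eqref{ass:curv} and \eqref{ass:vol}. Then $M$ is $K$-approximable, with a constant $K$ depending only on $n$ and $\theta$. The image of $\pi$ may be taken to be a maximal $1$-separated subset of $M$.
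\end{Theorem}

\begin{Corollary}\label{cor:main}
Let $n\ge2$.
\begin{enumerate}[(i)]
\item Every complete noncompact $n$-manifold with nonnegative sectional curvature and Euclidean volume growth is $K$-approximable for some $K$.
\item Let $\kappa\ge1$. The boundary of a smooth convex body of $\R^{n+1}$ lying between concentric balls of radii $R$ and $\kappa R$, with its intrinsic distance, is $K(n,\kappa)$-approximable for every $R>0$.
\item There exists a graph $G$ of bounded degree with vertex set $\Z^n$ such that $\sup_{x,y}\bigl|d_G(x,y)-\|x-y\|_2\bigr|<\infty$.
\end{enumerate}
\end{Corollary}

\subsection{Open questions and related works}

\paragraph{Highway constructions.}
Sparse hierarchies of long straight paths were used by H\"aggstr\"om and Meester \cite{HM95} to prescribe the limit shape in stationary first-passage percolation. Cai, Chen, Du, Filtser, Pettie and Skora \cite{Cai26} used such a hierarchy to approximate the Euclidean distance on a weighted grid with polynomial error, and \cite{PT26} builds on their method. Benjamini \cite{Ben26} obtained a bounded error for the distances to two fixed points of the plane. Our construction also starts from a hierarchy of highways. The difference is that ours are too numerous to be disjoint, so they have to share edges.

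\paragraph{Weaker assumptions.}
We do not know whether \eqref{ass:vol} can be removed, nor whether sectional curvature can be replaced by Ricci curvature. Our graphs are not claimed to be planar when $n=2$, and the constant $K$ we obtain is very large.

\subsection{Outline of the proofs}

In Section~\ref{sec:geo} we collect consequences of the Toponogov and Bishop inequalities. A geodesic of length $\ell$ may be moved sideways by $\sqrt{\ell\delta}$ at a cost $O(\delta)$. We define the \emph{load} of a family of geodesics as the number of them that coincide at this precision.

In Section~\ref{sec:net} we introduce \emph{admissible networks} at scale $(\ell,\delta)$. These are directed graphs of bounded load, with edges of length about $\ell$, which reproduce long distances up to $O(\delta)$. Proposition~\ref{prop:descent} turns such a network into one at scale $(\ell/\Lambda,Q\delta)$, for constants $\Lambda$ and $Q$. Starting from the empty network with $\ell$ huge and $\delta$ tiny, we reach $\ell=O(1)$ and $\delta=1$, which gives the theorem.

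In Section~\ref{sec:descent} we deduce Proposition~\ref{prop:descent} from a merging statement, Proposition~\ref{prop:merge}. It divides the load by an arbitrarily large factor, while multiplying the errors by a constant that does not depend on this factor.

In Section~\ref{sec:merge} we prove the merging statement. Edges that cross at distinct small angles are glued at the crossing, then identified on both sides of it, as in Stallings' foldings \cite{Sta83}. Gluing creates no harmful shortcut if the crossings are far apart, because each change of edge then wastes length. Folding costs little if the identified parts are short. Both conditions together allow us to merge only a small fraction of each edge, so we repeat the operation on many scales, in the gaps of a Cantor-like pattern. The load is first bounded in expectation, using the Liouville measure, then everywhere, using the rounding method of Beck and Fiala \cite{BF81}. Controlling congestion one scale at a time is an idea familiar from packet routing \cite{LMR94}.

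\subsection{Notations and conventions}

\paragraph{Geodesics.}
We write $|xy|$ for the distance in $M$ and $\B(x,r)$ for closed balls. Geodesics have unit speed and are defined on $\R$. We denote by $\gamma_\xi$ the geodesic with initial velocity $\xi$. A \emph{segment} is a minimizing geodesic arc. A \emph{direction from $x$ to $y$} is the initial velocity of a segment from $x$ to $y$. A geodesic $\gamma$ is \emph{$\eps$-minimizing} on an interval $J$ if $|\gamma(s)\gamma(t)|\ge|s-t|-\eps$ for all $s,t\in J$. The \emph{excess} of a chain of points $x_0,\dots,x_m$ is $\sum_i|x_ix_{i+1}|-|x_0x_m|$. Passing to a subchain does not increase the excess.

\paragraph{Measures.}
We denote by $\lambda$ the Liouville measure on the unit tangent bundle. It is invariant under the geodesic flow. We use the Bishop and Bishop--Gromov inequalities (see \cite{Cha06}): the volume element in polar coordinates is at most $t^{n-1}\,dt\,du$ up to the cut locus, and $r^{-n}\vol\B(x,r)$ is nonincreasing. The \emph{occupation measure} of a family of segments gives to a set of unit vectors the total time their velocities spend in it. The \emph{intensity} of a random finite family of vectors is its expected counting measure. All choices of segments or of nearby points are made in a Borel way.

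\paragraph{Constants.}
The letters $C,C_1,C_2$ and the notation $O(\cdot)$ refer to constants depending only on $n$ and $\theta$. We will choose parameters in the order
\begin{equation}\label{eq:order}
 Q,\quad N_1,\quad \eta,\quad \Lambda,\quad D,\quad N,\quad \ell_0 .
\end{equation}
The constants $C$ depend on none of them. The letter $A$ denotes constants that may also depend on $Q,N_1,\eta,\Lambda$, and $A_D$ denotes constants that may depend on $D$ as well. The values of $C$, $A$ and $A_D$ may change from line to line.

\section{Geometric preliminaries}\label{sec:geo}

\subsection{Almost minimizing geodesics}

Toponogov's hinge theorem (\cite{CE75}, Theorem~2.2) states that if $u,\xi$ are unit vectors at the same point and $\gamma_u$ is minimizing on $[0,r]$, then
\begin{equation}\label{eq:top}
 |\gamma_u(r)\gamma_\xi(t)|\le\|ru-t\xi\|\qquad\text{for all }t\in\R.
\end{equation}
Since $\|ru-t\xi\|^2=(r+t)^2-rt\|u+\xi\|^2$, for $r,t>0$ we get
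\begin{equation}\label{eq:ang}
 |\gamma_u(r)\gamma_\xi(t)|\ge r+t-\eps\quad\Longrightarrow\quad\|u+\xi\|^2\le\frac{4\eps}{\min(r,t)}.
\end{equation}

\begin{Lemma}\label{lem:chain}
Let $s_0<\dots<s_m$ and let $\gamma$ be $\eps$-minimizing on $[s_0,s_m]$. Let $x_0=\gamma(s_0)$, $x_m=\gamma(s_m)$, and assume that for $0<i<m$,
\[ |x_i\gamma(s_i)|^2\le\eps\min(s_i-s_{i-1},\,s_{i+1}-s_i). \]
Then the chain $x_0,\dots,x_m$ has excess at most $8m\eps$.
\end{Lemma}
\begin{proof}
Fix $0<i<m$, let $2h$ be the minimum above and $p^\pm=\gamma(s_i\pm h)$. It suffices to show that $|p^-x_i|+|x_ip^+|\le2h+8\eps$. Write $x_i=\exp_{\gamma(s_i)}V$ with $\|V\|^2\le2\eps h$. If $h\le2\eps$, the triangle inequality is enough. Otherwise the distances $r^\pm=|\gamma(s_i)p^\pm|$ lie in $[h/2,h]$. By \eqref{eq:ang}, directions $u^\pm$ from $\gamma(s_i)$ to $p^\pm$ satisfy $\|u^++u^-\|^2\le8\eps/h$. By \eqref{eq:top},
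\[ |p^\pm x_i|\le r^\pm-\langle u^\pm,V\rangle+\frac{\|V\|^2}{2r^\pm}. \]
Adding these two inequalities gives the claim.
\end{proof}

\begin{Lemma}\label{lem:fellow}
Let $\gamma$ be $\eps$-minimizing on an interval $J\supseteq[-h,2h]$ and let $r\ge\sqrt{\eps h}$. Let $\xi$ be a unit vector at a point $x$ such that $r_0:=|x\gamma(0)|\le r$. Assume one of the following:
\begin{enumerate}[(a)]
\item $\xi$ is within $r/h$ of a direction from $x$ to $\gamma(t_0)$, for some $t_0\in J$ with $t_0\ge h$.
\item $\gamma_\xi$ is $\eps$-minimizing on $[0,h]$ and $|\gamma_\xi(h)\gamma(h)|\le r$.
\item $r_0=0$ and $\|\xi-\dot\gamma(0)\|\le r/h$.
\end{enumerate}
Then for all $t\in J$,
\begin{equation}\label{eq:fellow}
 |\gamma_\xi(t)\gamma(t)|\le C\bigl(r_0+\sqrt{\eps|t|}+r|t|/h\bigr)\le Cr(1+|t|/h).
\end{equation}
Moreover, if $r_0=0$ then $\|\xi-\dot\gamma(0)\|\le Cr/h$.
\end{Lemma}
\begin{proof}
We may assume $r<h/8$, as the conclusions are trivial otherwise. Let $u_t$ denote any direction from $x$ to $\gamma(t)$. If $t,-t'\in J$ and $m:=\min(t,t')>2(r_0+\eps)$, then Lemma~\ref{lem:chain} and \eqref{eq:ang} give
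\begin{equation}\label{eq:dirs}
 \|u_t+u_{-t'}\|\le C\bigl(r_0/m+\sqrt{\eps/m}\bigr).
\end{equation}
We claim that $\|\xi+u_{-h}\|\le Cr/h$. Under (a), this follows from \eqref{eq:dirs}. Under (b), the chain $\gamma(-h),x,\gamma_\xi(h),\gamma(2h)$ has excess at most $Cr^2/h$ by Lemma~\ref{lem:chain}, and \eqref{eq:ang} applies. When $r_0=0$, the vector $\dot\gamma(0)$ itself satisfies (b). This proves the claim under (c), and also the last assertion of the lemma.

For $|t|>2(r_0+\eps)$, the claim and \eqref{eq:dirs} yield
\[ \|u_t-\operatorname{sgn}(t)\xi\|\le C\bigl(r/h+r_0/|t|+\sqrt{\eps/|t|}\bigr). \]
As $|x\gamma(t)|$ differs from $|t|$ by at most $r_0+\eps$, \eqref{eq:top} gives \eqref{eq:fellow}. For smaller $|t|$, the trivial bound $r_0+2|t|$ is enough.
\end{proof}

We say that a segment from $x$ to $y$ is \emph{$(h,\eps)$-calibrated} by a pair of points $(p,q)$ if $|px|,|xy|,|yq|\ge h$ and the chain $p,x,y,q$ has excess at most $\eps$.

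\begin{Lemma}\label{lem:calib}
Let $\eps\le h/4$ and let $\xi$ be the velocity, at any of its points $z$, of a segment that is $(h,\eps)$-calibrated by $(p,q)$. For all directions $u_p,u_q$ from $z$ to $p,q$,
\[ \|\xi+u_p\|\le C\sqrt{\eps/h}\quad\text{and}\quad\|\xi-u_q\|\le C\sqrt{\eps/h}. \]
Moreover, $\gamma_\xi$ is $C\eps$-minimizing on $[-h/4,h/4]$.
\end{Lemma}
\begin{proof}
The chain $p,x,z,y,q$ has excess at most $\eps$. Hence $|pz|,|zq|\ge3h/4$, and \eqref{eq:ang} bounds $\|u_p+u_q\|$. One of $|xz|,|zy|$ is at least $h/2$, so \eqref{eq:ang} also bounds $\|\xi-u_q\|$ or $\|\xi+u_p\|$. This proves the first part. With $t=h/4$, \eqref{eq:top} now gives
\[ |\gamma_\xi(t)q|\le|zq|-t+t\|\xi-u_q\|^2\le|zq|-t+C\eps, \]
and likewise $|p\gamma_\xi(-t)|\le|pz|-t+C\eps$. The triangle inequality yields $|\gamma_\xi(-t)\gamma_\xi(t)|\ge2t-C\eps$.
\end{proof}

\subsection{Counting geodesics}

\begin{Definition}
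A \emph{scale} is a pair $(\ell,\delta)$ with $\ell\ge10^4\delta>0$. Its \emph{width} is $w=\sqrt{\ell\delta}$. At a given scale, a unit vector $\xi$ is \emph{straight} if $\gamma_\xi$ is $\delta$-minimizing on $[-10\ell,10\ell]$. Its \emph{trace} is then
\[ \Omega(\xi)=\bigcup_{0\le s\le\ell}\B(\gamma_\xi(s),w)\times\B(\gamma_\xi(s+\ell),w)\subseteq M\times M. \]
Two straight vectors are \emph{neighbours} if their traces meet. The \emph{load} of a family of straight vectors is the largest number of its traces having a common point. A \emph{net} of a set of straight vectors is a maximal subset with load at most $1$. For $\kappa\ge1$, we say that $\xi$ \emph{$\kappa$-follows} a geodesic $\gamma$ if there exists $|s|\le\kappa\ell$ such that $|\gamma_\xi(t)\gamma(s+t)|\le\kappa w$ for all $t\in[0,2\ell]$.
\end{Definition}

The balls $\B(\gamma_\xi(3jw),w)$, for integers $0\le j\le\ell/3w$, are disjoint. Hence by \eqref{ass:vol},
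\begin{equation}\label{eq:trace}
 \vol\Omega(\xi)\ge C^{-1}\ell w^{2n-1}.
\end{equation}
In particular nets are locally finite. For a straight vector $g$, let $\cU_g$ be the compact set of straight vectors that can be reached from $g$ in at most three steps between neighbours.

\begin{Lemma}\label{lem:count}
Fix a scale $(\ell,\delta)$.
\begin{enumerate}[(i)]
\item Let $\xi,\xi'$ be neighbours, with $\gamma_\xi$ being $\delta$-minimizing on $J\supseteq[-10\ell,10\ell]$. There exists $|s|\le\ell$ such that $|\gamma_{\xi'}(t)\gamma_\xi(s+t)|\le Cw(1+|t|/\ell)$ whenever $s+t\in J$.
\item In a family with load at most $N$, at most $C\kappa^{2n}N$ vectors $\kappa$-follow a given geodesic.
\item We have $\lambda(\cU_g)\le C\ell\delta^{n-1}$. When $g$ ranges over a net, each vector lies in at most $C$ sets $\cU_g$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Item (i) is Lemma~\ref{lem:fellow}(b). In (ii), the traces under consideration are covered by $C\ell/w$ products of two balls of radius $3\kappa w$, and we conclude by \eqref{eq:trace}.

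Let $\zeta\in\cU_g$. By (i), there exists $|s|\le3\ell$ such that $|\gamma_\zeta(t)\gamma_g(s+t)|\le Cw$ for $|t|\le7\ell$. Thus $g$ $C$-follows $\gamma_\zeta$, and (ii) bounds the overlap. The base point of $\zeta$ lies in a set of volume $C\ell w^{n-1}$. If two vectors of $\cU_g$ have the same base point, their shifts $s$ differ by at most $Cw$, so their geodesics are within $Cw$ at time $\ell$. By Lemma~\ref{lem:fellow}, the two vectors are within $Cw/\ell$. Hence $\lambda(\cU_g)\le C\ell w^{n-1}(w/\ell)^{n-1}$.
\end{proof}

\begin{Lemma}\label{lem:random}
Let $r\le\min(H,\diam M)$ and $|xp|\le H$. If $y$ is uniform in $\B(p,r)$, the direction from $x$ to $y$ has density at most $C(H/r)^{n-1}$ on the unit sphere at $x$.
\end{Lemma}
\begin{proof}
A segment issued from $x$ spends time at most $2r$ in $\B(p,r)$, at distance at most $2H$ from $x$. Use polar coordinates and \eqref{ass:vol}.
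\end{proof}

\section{From networks to graphs}\label{sec:net}

\subsection{Admissible networks}

A \emph{network} is a finite directed multigraph without isolated vertices, with the following data. Each vertex $v$ has a position $x_v\in M$. Each edge $e=(u,v)$ has a segment $\gamma_e$ from $x_u=\gamma_e(0)$ to $x_v$, whose length we denote by $|e|$, and a real \emph{duration} $\tau(e)$. Paths in a network are directed, and durations add along paths.

The network is \emph{$\Delta$-accurate} if $\tau(e)\le|e|+\Delta$ for every edge, and
\begin{equation}\label{eq:accurate}
 \tau(P)\ge|x_ux_v|-\Delta\qquad\text{for every path $P$ from $u$ to $v$.}
\end{equation}
It is \emph{$\delta$-integral} if there exist \emph{phases} $\phi(v)\in\R/\delta\Z$ such that $\tau(e)=\phi(v)-\phi(u)$ modulo $\delta$ for every edge $e=(u,v)$. Cutting edges into pieces, with proportional durations, preserves integrality and turns a $\Delta$-accurate network into a $3\Delta$-accurate one.

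\begin{Definition}\label{def:adm}
Fix a bounded set $\cK\subseteq M$. Consider a network in which some vertices are \emph{marked} and each vertex $v$ carries a unit vector $\xi_v$ at $x_v$. It is \emph{admissible} at scale $(\ell,\delta)$ if:
\begin{enumerate}
\item[(A1)] It is $2\delta$-accurate, and every edge satisfies $\tau(e)\in\delta\Z$ and $\ell\le|e|\le2\ell$.
\item[(A2)] The vectors $\xi_v$ and all velocities along edges are straight. At each vertex $v$, the velocities of all incoming and outgoing edges are within $w/\ell$ of $\xi_v$.
\item[(A3)] The initial velocities of the edges have load at most $N$. The vectors of the marked vertices have load at most $N_1$. Degrees are at most $2D$, and at most $D$ at marked vertices.
\item[(A4)] Let $\sigma:[0,T]\to M$ be a segment with endpoints in $\cK$ and $T\ge1000\ell$. There exist marked vertices $u,v$, times $s,s'\in[99\ell,101\ell]$ and a path $P$ from $u$ to $v$ such that $|x_u\sigma(s)|\le w$, $|x_v\sigma(T-s')|\le w$ and
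\[ |\sigma(0)x_u|+\tau(P)+|x_v\sigma(T)|\le T+2\delta. \]
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:descent}
The parameters \eqref{eq:order} may be chosen, depending only on $n$ and $\theta$, with $Q,\Lambda\ge2$ and $\ell_0\ge10^4$, so that the following holds for every $\cK$. If $\ell/\delta\ge\ell_0$ and there exists an admissible network at scale $(\ell,\delta)$, then there exists one at scale $(\ell/\Lambda,Q\delta)$.
\end{Proposition}

We postpone its proof to Section~\ref{sec:descent}, and first derive our main results from it.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a bounded set $\cK$. For large $k$, the empty network is admissible at scale $(\Lambda^k\ell_0,Q^{-k})$. Applying Proposition~\ref{prop:descent} $k$ times gives an admissible network $\cN$ at scale $(\ell_0,1)$. Its durations are positive integers.

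We first forget the orientations. We claim that every undirected walk from $u$ to $v$ in $\cN$ has total duration at least $|x_ux_v|-6$. Suppose that the walk changes orientation $m$ times. At each turning vertex, the two edges are both incoming or both outgoing. By (A2) and \eqref{eq:top}, their points at distance $\ell_0/2$ from the vertex are within $\sqrt{\ell_0}$ of each other. Remove these two portions of length $\ell_0/2$ at each turn. Apply (A1) to the first edge, the last edge and the middle part of each of the $m+1$ directed runs. If $\tau$ is the total duration, we get
\[ |x_ux_v|\le\tau+6(m+1)-m\ell_0+m\sqrt{\ell_0}\le\tau+6. \]

Let $X$ be a maximal $1$-separated subset of $M$. Define a graph $G_\cK$ as follows. Replace each edge $e$ of $\cN$ by an undirected path of $\tau(e)$ edges. Add $X$ to the vertices, and join any two points of $X$ at distance at most $3$ by a path of $3$ edges. Join each vertex of $\cN$ to a nearest point of $X$ by a path of $4$ edges. The claim gives $d_{G_\cK}(x,y)\ge|xy|$ for all $x,y\in X$. Besides, $d_{G_\cK}(x,y)\le3|xy|+3$ on $X$. Together with (A4), this gives $d_{G_\cK}(x,y)\le|xy|+C\ell_0$ for all $x,y\in X\cap\cK$.

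By (A3) and \eqref{eq:trace}, a unit ball meets at most $C\ell_0^{2n}N$ edges of $\cN$. Map each vertex of $G_\cK$ to a point of $X$ closest to it in $G_\cK$, and call this map $\pi$. The degrees, the sizes of the fibres of $\pi$ and the distances $d_{G_\cK}(v,\pi(v))$ are bounded in terms of $n$ and $\theta$.

Finally, let $\cK$ increase to $M$. We may label the vertices of all the $G_\cK$ by a set $X\times F$, with $F$ finite, so that $\pi$ is the first projection and $X$ keeps the same labels. Each label has finitely many possible neighbours, so a subsequence of the graphs converges locally. All the bounds above pass to the limit graph, which therefore satisfies \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (i), \eqref{ass:vol} follows from the Bishop--Gromov inequality. In (ii), projections onto convex sets are $1$-Lipschitz, so the hypersurface has diameter at most $\pi\kappa R$ and volume at least that of the inner sphere. The same inequality gives \eqref{ass:vol}.

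For (iii), we use the rescaling argument of \cite{PT26}. Take the graph given by Theorem~\ref{thm:main} for $\R^n$ and subdivide each edge into $s$ edges. Extend $\pi$ by giving each new vertex the image of an endpoint of its edge. The fibres now have size $O(s)$. The open balls of radius $s/2$ centred on $sX$ are disjoint and each contains at least $C^{-1}s^n$ lattice points. For large $s$, we may thus place each fibre injectively on the lattice points of its ball. Attach each unused lattice point as a leaf to a used one at distance at most $2s$.
\end{proof}

\section{Descending one scale}\label{sec:descent}

From now on $\cN$ is an admissible network at scale $(\ell,\delta)$, the integer $Q$ is larger than a suitable constant $C$, and $0<\eta<1/100$. We set
\[ \ell'=\ell/\Lambda,\qquad\delta'=Q\delta,\qquad w'=\sqrt{\ell'\delta'}. \]
All lengths below are fixed multiples of $\ell$, and all widths are fixed multiples of $w$. We take $\ell_0$ so large that every width is much smaller than every length, and much larger than $\delta'$.

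We will move each vertex $v$ to a point $x_v^*$ within $w$ of $\gamma_{\xi_v}([0,\ell/4])$. Its progress is measured by
\[ \psi(v)=|\gamma_{\xi_v}(-10\ell)\,x_v^*|-|\gamma_{\xi_v}(-10\ell)\,x_v|. \]

\begin{Lemma}\label{lem:move}
Let $\ell/2\le|x_vz|\le\ell$. If a direction from $x_v$ to $z$ is within $O(w/\ell)$ of $\pm\xi_v$, then $|x_v^*z|=|x_vz|\mp\psi(v)+O(\delta)$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:fellow}(c), $z$ is within $Cw$ of $\gamma_{\xi_v}(\pm|x_vz|)$. For $x\in\{x_v,x_v^*\}$, Lemma~\ref{lem:chain} gives $|xz|=\pm\bigl(|\gamma_{\xi_v}(-10\ell)z|-|\gamma_{\xi_v}(-10\ell)x|\bigr)+O(\delta)$. Subtract the two identities.
\end{proof}

The following statement is proved in Section~\ref{sec:merge}. Recall that the constants $C$ do not depend on $\eta$.

\begin{Proposition}\label{prop:merge}
For a suitable $\Lambda=\Lambda(\eta)\ge1000$, there exists a network $\cN^*$ containing the vertices of $\cN$, with positions $x_v^*$ as above, such that:
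\begin{enumerate}[(i)]
\item For each edge $e=(u,v)$ of $\cN$, there is a path from $u$ to $v$ in $\cN^*$ with duration $\tau(e)+\psi(v)-\psi(u)$.
\item $\cN^*$ is $C\delta$-accurate and $\delta$-integral, and its edges have length at least $\ell'$. The vertices of $\cN$ keep their degree, and the other vertices have degree at most $C\eta^{-2n}$.
\item Each velocity along an edge generates a geodesic that is $C\delta$-minimizing on $[-10\ell',10\ell']$. Velocities of edges at a common vertex differ by at most $C\sqrt{\delta/\ell'}$.
\item If the edges are cut into pieces with lengths in $[\ell',2\ell']$, the initial velocities of the pieces have load at most $C\eta Q^{n-1}N+A_D$ at scale $(\ell',\delta')$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
We add edges to $\cN^*$, then round the durations.

\emph{Step 1: new edges.}
Take a net, at scale $(\ell',\delta)$, of the set of vectors whose geodesic is minimizing on $[-10\ell',10\ell']$. We call its elements \emph{ports}, and regard a port $g$ as a vertex located at $z_g=\gamma_g(0)$.

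Let $\sigma:[0,T]\to M$ be a segment from $p\in\cK$ to $q\in\cK$, with $T\ge1000\ell'$. Choose ports $g$ and $g'$ that are neighbours of $\dot\sigma(100\ell')$ and $\dot\sigma(T-100\ell')$. By Lemma~\ref{lem:count}(i), for some $s\in[99\ell',101\ell']$,
\begin{equation}\label{eq:port}
 |\gamma_g(t)\sigma(s+t)|\le C\sqrt{\ell'\delta}\qquad\text{for }|t|\le10\ell',
\end{equation}
and similarly for $g'$ near the other end.

If $T<1000\ell$, add an edge from $g$ to $g'$. By Lemma~\ref{lem:chain}, the chain $p,z_g,z_{g'},q$ has excess at most $C\delta$.

Otherwise, let $u,v,P$ be given by (A4), and add edges from $g$ to $u$ and from $v$ to $g'$. By (A1) and (A4), the first and last edges of $P$ are $(\ell,6\delta)$-calibrated by $(p,q)$. By Lemma~\ref{lem:calib} and (A2), the vectors $\xi_u$ and $\xi_v$ are within $Cw/\ell$ of the directions to $q$ and of the opposites of the directions to $p$. This has two consequences. First, by Lemma~\ref{lem:fellow}(a), their geodesics stay within $Cw$ of $\sigma$, suitably shifted, during $[-10\ell,10\ell]$. Lemma~\ref{lem:chain} then shows that the chain $p,z_g,x_u^*,x_v^*,z_{g'},q$ has excess at most $C\delta$. Second, Lemma~\ref{lem:move}, applied to points on segments from $x_u$ to $p$ and from $x_v$ to $q$, gives
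\[ |px_u^*|\le|px_u|+\psi(u)+C\delta,\qquad|x_v^*q|\le|x_vq|-\psi(v)+C\delta. \]
Hence the path $P^*$ of $\cN^*$ corresponding to $P$ satisfies
\begin{equation}\label{eq:served}
 |px_u^*|+\tau(P^*)+|x_v^*q|\le T+C\delta.
\end{equation}

We do this for all $\sigma$, adding at most one edge for each ordered pair of vertices, and we discard the unused ports. Finitely many edges are added, since $\cK$ is bounded. Let $\Delta=C\delta$ be the accuracy of $\cN^*$. Give the ports phase $0$, and give each new edge $e$ a duration in $[|e|+\Delta,|e|+\Delta+\delta]$ compatible with the phases. A path with $m$ new edges contains at most $m+1$ maximal subpaths in $\cN^*$, so \eqref{eq:accurate} still holds with the same $\Delta$. In both cases above we have found a path $P'$ from $g$ to $g'$ such that
\begin{equation}\label{eq:served2}
 |pz_g|+\tau(P')+|z_{g'}q|\le T+C\delta.
\end{equation}

\emph{Step 2: directions.}
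An edge added for $\sigma$ is $(90\ell',C\delta)$-calibrated by $(p,q)$. The segments $\gamma_g([0,\ell'])$ and $\gamma_{g'}([0,\ell'])$ are $(\ell',C\delta)$-calibrated by $(p,q)$, by \eqref{eq:port} and Lemma~\ref{lem:chain}. So are the first and last edges of $P^*$, by \eqref{eq:served}. Lemma~\ref{lem:calib} now shows that item (iii) of Proposition~\ref{prop:merge} holds for the enlarged network, and that velocities at a port $g$ are within $C\sqrt{\delta/\ell'}$ of $g$.

Cut all edges into pieces with lengths in $[\ell',2\ell']$. The ports become the only marked vertices. We set $\xi_g=g$ at a port, and take for the vector of any other vertex the velocity of an incident edge. If $Q$ is large enough, (A2) holds at scale $(\ell',\delta')$.

\emph{Step 3: the new edges are few.}
Let $\zeta$ be straight at scale $(\ell',\delta')$. We claim that at most $A$ of the edges added in Step~1 have a velocity that is a neighbour of $\zeta$ at this scale. Let $e$ be such an edge, added for $\sigma$, with its tail near $\sigma(s)$. By Step~2 and Lemma~\ref{lem:fellow}(a), with $h=\ell'$, we have $|\gamma_e(t)\sigma(s+t)|\le Aw'$ for $0\le t\le|e|+2\ell'$. Thus $\gamma_\zeta$, suitably shifted, is within $Aw'$ of $\sigma$ at two times $\ell'$ apart. By Lemma~\ref{lem:fellow}(b), it stays within $Aw'$ of $\sigma$ on $[0,T]\cap[s-2000\ell,s+2000\ell]$.

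Consequently the vectors attached to both ends of $e$ $A$-follow $\gamma_\zeta$. Here we use the scale $(\ell',\delta)$ for a port, and the scale $(\ell,\delta)$ and the old vector for a marked vertex of $\cN$. These two families have loads at most $1$ and $N_1$, so Lemma~\ref{lem:count}(ii) proves the claim.

Each new edge has at most $A$ pieces, so these pieces have load at most $A$. Velocities at a common vertex are neighbours when $Q$ is large, by Step~2 and Lemma~\ref{lem:fellow}(c). Hence each vertex receives at most $A$ new edges. Finally, by Lemma~\ref{lem:count}(i) and (ii), the ports have load at most $CQ^n$ at scale $(\ell',\delta')$.

\emph{Step 4: rounding the durations.}
Our network is $C\delta$-accurate and $\delta$-integral. Replace each vertex $v$ by $Q$ copies $(v,t)$, where $t\in[0,\delta')$ equals $\phi(v)$ modulo $\delta$. Copies inherit the position, the vector and the mark. For each edge $e=(u,v)$ and each copy $(u,t)$, there is exactly one copy $(v,t')$ such that $t+\tau(e)-t'\in\delta'\Z$. Join them by a copy of $e$ with this number as its duration.

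Degrees are unchanged and loads are multiplied by $Q$. Paths lift and project, and their durations change by less than $\delta'$. We fix $Q$ so large that the previous requirements hold and $C\delta\le\delta'$, $C\sqrt{\ell'\delta}\le w'$. Then (A1) and (A2) hold at scale $(\ell',\delta')$, and so does (A4), by \eqref{eq:port} and \eqref{eq:served2}.

It remains to ensure (A3). Set $N_1=CQ^{n+1}$. The load of the edges is at most $C\eta Q^nN+A_D$. Choose $\eta$ so that $C\eta Q^n\le1/2$, which fixes $\Lambda$. Choose $D$ larger than $C\eta^{-2n}$ and than the bound of Step~3 on the number of new edges at a vertex. Among the old vertices only the marked ones receive new edges, so the degree conditions hold. Finally choose $N\ge2A_D$.
\end{proof}

\section{Merging edges}\label{sec:merge}

In this section we prove Proposition~\ref{prop:merge}. The construction is random. Items (i)--(iii) hold for every outcome, and we select an outcome satisfying (iv) in Section~\ref{subsec:load}.

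\subsection{Spreading the edges}

Independently for each vertex $v$ of $\cN$, let $U_v$ be uniform in $[0,\ell/4]$ and let $x_v^*$ be uniform in $\B(\gamma_{\xi_v}(U_v),w)$. Replace each edge $e=(u,v)$ by a segment from $x_u^*$ to $x_v^*$, called a \emph{road}, with duration $\tau^*(e)=\tau(e)+\psi(v)-\psi(u)$. The phases $\psi(v)$ make this network $\delta$-integral.

\begin{Lemma}\label{lem:roads}
\leavevmode
\begin{enumerate}[(i)]
\item Roads have lengths in $[\ell/2,3\ell]$. Each road incident to $v$ is $(\ell/2,C\delta)$-calibrated by the pair $(\gamma_{\xi_v}(-10\ell),\gamma_{\xi_v}(10\ell))$.
\item The network of roads is $C\delta$-accurate.
\item The initial velocities of the roads have intensity at most $\rho\lambda$, where $\rho=CN/(\ell\delta^{n-1})$. The same holds for the final velocities.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $e=(u,v)$. By (A2) and Lemma~\ref{lem:fellow}(c), the geodesics $\gamma_{\xi_u}(t)$, $\gamma_e(t)$ and $\gamma_{\xi_v}(t-|e|)$ are within $Cw$ of each other for $|t|\le8\ell$. In particular $x_u^*$ and $x_v^*$ are within $Cw$ of $\gamma_e(U_u)$ and $\gamma_e(|e|+U_v)$. Lemma~\ref{lem:chain} gives (i).

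Let $z$ be the midpoint of $e$. By Lemma~\ref{lem:chain}, the chain $x_u^*,z,x_v^*$ has excess $O(\delta)$. By Lemma~\ref{lem:move},
\begin{equation}\label{eq:mid}
 |x_u^*z|=|e|/2-\psi(u)+O(\delta),\qquad|zx_v^*|=|e|/2+\psi(v)+O(\delta).
\end{equation}
Hence $\tau^*(e)=|x_u^*x_v^*|+O(\delta)$. Now let $P$ be a path of $\cN$ with first edge $e$ and last edge $e'$. By (A1), their midpoints are at distance at most $\tau(P)-|e|/2-|e'|/2+6\delta$. Together with \eqref{eq:mid}, this proves (ii).

The point $x_u^*$ has density at most $C/(\ell w^{n-1})$, because $\gamma_{\xi_u}|_{[0,\ell/4]}$ spends time at most $3w$ in a ball of radius $w$. By Lemma~\ref{lem:random}, the initial velocity of the road has density at most $C/(\ell\delta^{n-1})$ with respect to $\lambda$. If $\zeta$ is a possible value of this velocity, then $\dot\gamma_e(0)$ $C$-follows $\gamma_\zeta$ by Lemma~\ref{lem:fellow}(b). By Lemma~\ref{lem:count}(ii), this happens for at most $CN$ edges. Final velocities are treated in the same way.
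\end{proof}

We now regard every point of a road as a possible end of a path. Draw independent variables $\omega_e$, uniform in $[0,\delta)$. We declare that the interior point at distance $t$ from the tail of the road $e=(u,v)$ is reached from $u$ in time $t+\omega_e$. It thus has phase $\psi(u)+t+\omega_e$. Between interior points of one road, duration equals distance. Call the result $\cN_0$. It is still $C\delta$-accurate.

\subsection{Rides and bundles}

\paragraph{The pattern.}
We choose lengths $\eta\ell\ge L_1>L_2>\cdots$ and finite sets $T_i\subset(0,3\ell)$, and we put $h_i=\eta^4L_i$. Start from $O_0=(0,3\ell)$. Given $O_{i-1}$, a finite union of open intervals, choose $L_i$ and $T_i$ so that the \emph{guards} $[s-3L_i,s+3L_i]$, $s\in T_i$, are disjoint, lie in $O_{i-1}$ and fill at least half of it. Set
\[ O_i=O_{i-1}\setminus\bigcup_{s\in T_i}[s-h_i,s+h_i]. \]
Each step removes a fraction at least $\eta^4/6$ of the remaining measure. We stop at an integer $S\ge\eta^{-4}$ such that $O_S$ has measure at most $\eta\ell$. Up to the factor $\ell$, this pattern depends only on $\eta$. We define $\Lambda$ by $\ell'=\eta h_S/100$. Note that
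\begin{equation}\label{eq:sum}
 \sum_{i=1}^S2h_i\,\#T_i\le3\ell.
\end{equation}

A \emph{ride of rank $i$} is a road together with a time $s\in T_i$ such that $s+3L_i$ is less than the length of the road. We describe it by the geodesic $c$ of the road, shifted so that time $s$ becomes $0$. When the rank is fixed we write
\begin{equation}\label{eq:param}
 L=L_i,\quad h=h_i,\quad r=\sqrt{\eta h\delta},\quad a=\frac h{\sqrt{\eta S}},\quad b=\sqrt{\frac{h\delta}S}.
\end{equation}
Then $b/a=r/h$, $b\le r$ and $a\le\eta h/10$.

\paragraph{Stations.}
For each rank, consider the scale with length $a$ and width $b$. Take a net of the vectors whose geodesic is minimizing on $[-3L,3L]$. We call its elements \emph{stations}, and write $z_g=\gamma_g(0)$. Assign to each ride $c$ a station $g$ that is a neighbour of $\dot c(0)$. Let $t_c\in[-3L,3L]$ minimize $|z_gc(t)|$. By Lemma~\ref{lem:count}(i), $|t_c|\le2a$ and
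\begin{equation}\label{eq:station}
 |\gamma_g(t)\,c(t_c+t)|\le C(b+r|t|/h)\qquad\text{for }|t|\le2L.
\end{equation}
Directions from $c(t_c)$ to $z_g$ are orthogonal to $\dot c(t_c)$, so \eqref{eq:top} gives $|z_gc(t_c+t)|^2\le t^2+Cb^2$. Since $c$ is minimizing, using this at $t$ and $-t$ yields
\begin{equation}\label{eq:foot}
 |z_g\,c(t_c+t)|=|t|+O(\delta/S)\qquad\text{for }h/2\le|t|\le2L.
\end{equation}

\paragraph{Types.}
Fix a maximal $\sqrt{L\delta}$-separated subset of $M$, and let $o$ be a point of it within $\sqrt{L\delta}$ of $c(t_c+L)$. Write the phase of $c(t_c)$ as $j\delta/S+\eps_c$, with $j\in\{0,\dots,S-1\}$ and $0\le\eps_c<\delta/S$. The \emph{type} of the ride is $(i,g,j,o)$.

We partition the rides with given $(i,g,j)$ into \emph{bundles}, in such a way that the points $o$ of two rides of a bundle are more than $C_2\sqrt{L\delta}$ apart. The constant $C_2\ge1$ is fixed in Lemma~\ref{lem:glue}. We use a greedy colouring, so that
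\begin{equation}\label{eq:greedy}
 \text{a station with at most $m$ rides of each type has at most $CSm$ bundles.}
\end{equation}
By \eqref{eq:station}, all points $o$ occurring at a station are within $CrL/h=C\eta^{-3/2}\sqrt{L\delta}$ of $\gamma_g(L)$. Hence a bundle contains at most $C\eta^{-2n}$ rides.

\subsection{Gluing and folding}

For $i=1,\dots,S$, we obtain $\cN_i$ from $\cN_{i-1}$ as follows. For each bundle of rank $i$, add a vertex at $z_g$ with phase $j\delta/S$, called a \emph{junction}. For each ride $c$ of the bundle, replace the part $c([-h,h])$ of its road by an edge from $c(-h)$ to the junction and an edge from the junction to $c(h)$. Give them the durations
\[ h+t_c-\eps_c\quad\text{and}\quad h-t_c+\eps_c. \]
The total duration of the road is unchanged and the network remains $\delta$-integral. By \eqref{eq:foot}, both durations differ from the corresponding lengths by $O(\delta/S)$.

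\begin{Lemma}\label{lem:glue}
If $C_2$ is large enough, depending only on $n$ and $\theta$, then $\cN_S$ is $C\delta$-accurate.
\end{Lemma}
\begin{proof}
Let $\Delta_i$ be the least constant for which \eqref{eq:accurate} holds in $\cN_i$, for paths whose ends are junctions or remaining points of roads. We have $\Delta_0\le C\delta$. We first show that
\begin{equation}\label{eq:step}
 \Delta_i\le\Delta_{i-1}+C\delta/S,
\end{equation}
provided that any two distinct rides $c,c'$ of a bundle of rank $i$ satisfy
\begin{equation}\label{eq:sep}
 |c(t_c-L)\,c'(t_{c'}+L)|\le2L-\Delta_{i-1}-\delta.
\end{equation}

The guards of rank $i$ are disjoint, avoid the rides of lower rank, and lie in the interior of roads. In $\cN_i$, a path can therefore enter or leave such a guard only through its ends or its junction.

Let $P$ be a path of $\cN_i$. Suppose that it starts at a junction of rank $i$, or at a point $c(t)$ with $t_c-L<t\le-h$ for a ride $c$ of rank $i$. We then remove its initial part, up to the end of the first edge leaving that junction, or all of $P$ if it stops earlier. We remove a final part of what is left in the symmetric way. Each removed part consists of a piece of road and at most two edges at a junction. Its duration is at least the distance between its ends, minus $C\delta/S$.

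Suppose that the remaining path changes ride at $m$ of its visits to junctions of rank $i$. Each change, from $c$ to $c'$, lies in a subpath from $c(t_c-L)$ to $c'(t_{c'}+L)$, and these subpaths do not overlap. Such a subpath has duration at least $2L-\delta$. By \eqref{eq:sep}, this exceeds the distance between its ends by at least $\Delta_{i-1}$. The $m+1$ complementary subpaths have the same ends and durations as paths of $\cN_{i-1}$, so each falls short of the distance by at most $\Delta_{i-1}$. Summing these estimates proves \eqref{eq:step}.

The constant in \eqref{eq:step} does not depend on $C_2$. As long as \eqref{eq:sep} holds, we thus have $\Delta_i\le C_1\delta$, with $C_1$ independent of $C_2$. Assume that $\Delta_{i-1}\le C_1\delta$ and that \eqref{eq:sep} fails for $c,c'$. Let $u^-,u,u'$ be directions from $z_g$ to $c(t_c-L)$, $c(t_c+L)$ and $c'(t_{c'}+L)$. By \eqref{eq:foot}, these three points are at distance $L+O(\delta)$ from $z_g$. By \eqref{eq:ang}, both $\|u^-+u\|$ and $\|u^-+u'\|$ are at most $C\sqrt{\delta/L}$. By \eqref{eq:top},
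\[ |c(t_c+L)\,c'(t_{c'}+L)|\le C\sqrt{L\delta}. \]
For $C_2$ large, this contradicts the definition of a bundle. The lemma follows by induction on $i$.
\end{proof}

We now fold each bundle. Independently for each of them, let $y^\pm$ be independent and uniform in the balls $\B(\gamma_g(\pm(1-\eta)h),r)$. Replace the junction by an edge from $y^-$ to $y^+$, called a \emph{lane}, with duration $|y^-z_g|+|z_gy^+|$. The edges that entered the junction now end at $y^-$, and their durations decrease by $|y^-z_g|$. Those that left it now start at $y^+$, and their durations decrease by $|z_gy^+|$. We call these edges \emph{ramps}. Let $\cN^*$ be the network formed by the lanes, the ramps and the remaining parts of the roads.

\begin{proof}[Proof of Proposition~\ref{prop:merge}, items (i)--(iii)]
Folding preserves integrality and the durations of all paths between points of roads. This gives (i). By \eqref{eq:station}, the points
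\[ \gamma_g(-L),\ c(-h),\ y^-,\ z_g,\ y^+,\ c(h),\ \gamma_g(L) \]
are within $Cr$ of $\gamma_g$, at increasing times separated by at least $3\eta h/4$. Since $r^2=\eta h\delta$, Lemma~\ref{lem:chain} shows that this chain has excess at most $C\delta$. Thus the durations of ramps and lanes are within $C\delta$ of their lengths. Removing at most two edges at each end of a path of $\cN^*$ leaves a path between points of roads, or nothing. By Lemma~\ref{lem:glue}, $\cN^*$ is $C\delta$-accurate. All its edges have length at least $\eta h_S/2$, and the bound on degrees follows from the bound on the size of bundles. This gives (ii).

A lane and its ramps are $(\eta h/2,C\delta)$-calibrated by $(\gamma_g(-L),\gamma_g(L))$. In the same way, the ramps of a ride $c$ are calibrated by $(c(-L),c(L))$, and $\dot c(\pm h)$ is a direction to $c(L)$. Together with Lemma~\ref{lem:roads}(i), Lemma~\ref{lem:calib} gives (iii).
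\end{proof}

\subsection{Upper bounding the load}\label{subsec:load}

\begin{Lemma}\label{lem:mean}
\leavevmode
\begin{enumerate}[(i)]
\item The expected occupation measure of the ramps and of the remaining parts of the roads is at most $C\eta\rho\ell\,\lambda$.
\item The expected number of rides of a given type of rank $i$ is at most $m_i/S$, where
\[ m_i=C\rho\,\#T_i\;a\,\bigl(b\sqrt{\delta/L}\bigr)^{n-1}. \]
\item Fix the roads and the bundles, and assume that every station of rank $i$ has at most $m$ bundles. Then the expected occupation measure of the lanes of rank $i$ is at most
\[ Cm\,\frac ha\Bigl(\frac h{rb}\Bigr)^{n-1}\lambda. \]
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:roads}(iii) and the invariance of $\lambda$, the velocities of the roads at any fixed distance from their tails have intensity at most $\rho\lambda$. The same is true from their heads.

(i) A remaining point of a road either has its distance to the tail in $O_S$, or is within $4L_1$ of the head. These points contribute at most $5\eta\rho\ell\lambda$.

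The vectors $\dot c(-h)$, for rides of rank $i$, have intensity at most $\rho\,\#T_i\,\lambda$. Given the roads, the ramp issued from $c(-h)$ has its initial velocity within $Cr/(\eta h)$ of $\dot c(-h)$, by Lemma~\ref{lem:fellow}(b). By Lemma~\ref{lem:random}, this velocity has density at most $C(\eta h/r)^{n-1}$ on the unit sphere. Hence the initial velocities of these ramps have intensity at most $C\rho\,\#T_i\,\lambda$. Ramps have length at most $2\eta h$, and outgoing ramps are treated by reversing time. Summing over $i$ with \eqref{eq:sum} proves (i).

(ii) Consider the possible values of $\dot c(0)$ for a ride with given $i,g,o$. By \eqref{eq:station}, $c(0)$ is within $Cb$ of $\gamma_g(-t_c)$, so it lies in a set of volume $Cab^{n-1}$. If two such rides satisfy $c(0)=c'(0)$, then $|t_c-t_{c'}|\le Cb$, so $c$ and $c'$ are within $C\sqrt{L\delta}$ at time $t_c+L$. By Lemma~\ref{lem:fellow}(b), $\|\dot c(0)-\dot c'(0)\|\le C\sqrt{\delta/L}$. The possible values thus have Liouville measure at most $Ca(b\sqrt{\delta/L})^{n-1}$. Thanks to the variables $\omega_e$, the index $j$ is uniform given the roads. This proves (ii).

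(iii) By Lemma~\ref{lem:random}, the initial velocity of a lane has density at most $Cr^{-n}(h/r)^{n-1}$. A segment spends time at most $2r$ in the ball containing $y^-$. Hence the expected occupation measure of one lane has density at most
\begin{equation}\label{eq:onelane}
 C(h/r^2)^{n-1}.
\end{equation}
Fix a unit vector $\zeta$, and consider the stations $g$ for which $\zeta$ is a velocity of some possible lane. By Lemma~\ref{lem:fellow}(b), for each of them there exists $|s_g|\le2h$ such that
\[ |\gamma_g(t)\gamma_\zeta(s_g+t)|\le Cr\qquad\text{for }|t|\le10h. \]
In particular, if there is such a station, then $\gamma_\zeta$ is $Cr$-minimizing on $[-5h,5h]$.

We bound the volume of the union of their traces. If $(x,y)\in\Omega(g)$, then $x$ is within $Cr$ of $\gamma_\zeta([-3h,3h])$, so it lies in a set of volume $Chr^{n-1}$. Suppose that also $(x,y')\in\Omega(g')$. The geodesics $\gamma_g$ and $\gamma_{g'}$ both pass within $b$ of $x$, and they are within $Cr$ of each other a time $h$ later. The first inequality in \eqref{eq:fellow}, with $\eps=0$, gives $|yy'|\le C(b+ra/h)\le Cb$. The union therefore has volume at most $Chr^{n-1}b^n$.

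The traces are disjoint, so by \eqref{eq:trace} there are at most $C(h/a)(r/b)^{n-1}$ such stations. Multiplying by $m$ and by \eqref{eq:onelane} proves (iii).
\end{proof}

To pass from expectations to bounds that hold everywhere, we use the following lemma, proved in Appendix~\ref{app:round}.

\begin{Lemma}\label{lem:round}
Let $Y=\sum_eY_e$ be a finite sum of random vectors with finitely many coordinates, all nonnegative, such that $\|Y_e\|_1\le H$. Assume that each $Y_e$ is a function of at most three variables from an independent family, and that each variable is involved in at most $k$ terms. Then there exists an outcome for which $Y\le\E Y+2k(2k+1)H$ in every coordinate.
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{prop:merge}, item (iv)]
Let $\mathcal G$ be a net of all straight vectors at scale $(\ell',\delta')$, and consider the sets $\cU_\xi$, $\xi\in\mathcal G$, at this scale. By item (iii), all velocities of $\cN^*$ are straight at this scale. Let $\nu$ be the occupation measure of $\cN^*$.

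Suppose that the traces of the initial velocities of $m$ pieces have a common point. Let $\xi\in\mathcal G$ be a neighbour of one of these vectors. During a time $\ell'$, the velocity of a piece remains a neighbour of its initial velocity, so it lies in $\cU_\xi$. Hence $m\ell'\le\nu(\cU_\xi)$, and the load is at most
\begin{equation}\label{eq:load}
 \max_{\xi\in\mathcal G}\nu(\cU_\xi)/\ell'.
\end{equation}

We first fix the variables $(U_v,x_v^*)$ and $\omega_e$. For an edge $e$ of $\cN$, define a vector $Y_e$ with two kinds of coordinates. For each type, it records the number of rides of that type on the road of $e$. For each $\xi\in\mathcal G$, it records the time spent in $\cU_\xi$ by the remaining parts of the road and by its ramps, averaged over the points $y^\pm$ and divided by $\ell'$.

The law of $y^\pm$ depends only on the station, so $Y_e$ depends only on $\omega_e$ and on the variables at the two ends of $e$. Only finitely many coordinates can be nonzero. By the overlap bound in Lemma~\ref{lem:count}(iii), $\|Y_e\|_1\le A$. Lemma~\ref{lem:round} provides an outcome for which no coordinate of $\sum_eY_e$ exceeds its mean by more than $A_D$.

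For this outcome, Lemma~\ref{lem:mean}(ii) and \eqref{eq:greedy} show that each station of rank $i$ has at most $Cm_i+A_D$ bundles. By \eqref{eq:param},
\[ \frac hr\sqrt{\frac\delta L}=\eta^{3/2}\qquad\text{and}\qquad\frac h{rb}=\frac{\sqrt{S/\eta}}{\delta}. \]
By Lemma~\ref{lem:mean}(iii) and \eqref{eq:sum}, the expected occupation measure of all the lanes thus has density at most
\[ \sum_{i=1}^SC\eta^{3(n-1)/2}\rho\,h_i\,\#T_i+A_D\delta^{1-n}\le C\eta\rho\ell+A_D\delta^{1-n}. \]
This is where we use $n\ge2$.

We then fix the points $y^\pm$ by a second application of Lemma~\ref{lem:round}. There is now one term for each bundle, which records the time spent in each $\cU_\xi$ by its lane and its ramps, divided by $\ell'$. Bundles have bounded size, so these terms have $\ell^1$-norm at most $A$.

Recall that $\rho\ell=CN\delta^{1-n}$, and that $\lambda(\cU_\xi)\le C\ell'(Q\delta)^{n-1}$ by Lemma~\ref{lem:count}(iii). Combining the two steps with Lemma~\ref{lem:mean}(i), we obtain for all $\xi\in\mathcal G$
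\[ \frac{\nu(\cU_\xi)}{\ell'}\le\bigl(C\eta\rho\ell+A_D\delta^{1-n}\bigr)\frac{\lambda(\cU_\xi)}{\ell'}+A_D\le C\eta Q^{n-1}N+A_D. \]
By \eqref{eq:load}, this completes the proof.
\end{proof}

\appendix
\section{Rounding a sum of random vectors}\label{app:round}

We prove Lemma~\ref{lem:round} by the iterated rounding argument of Beck and Fiala \cite{BF81}. For sums of independent terms, a result of this form is due to Karp, Leighton, Rivest, Thompson, Vazirani and Vazirani \cite{KLR87}.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
First consider a finite sum $\sum_iZ_i$, where each $Z_i$ is a function of its own variable, has nonnegative coordinates and satisfies $\|Z_i\|_1\le H'$. We show that some outcome exceeds the mean by at most $2H'$ in every coordinate.

Write $\E Z_i=\sum_jp_{ij}z_{ij}$ as a finite convex combination of values of $Z_i$. Call a pair $(i,j)$ \emph{fractional} if $0<p_{ij}<1$. Call a coordinate $\alpha$ \emph{active} if the sum of $z_{ij}(\alpha)$ over fractional pairs exceeds $2H'$. Suppose that there are $m>0$ fractional pairs. Then fewer than $m/2$ coordinates are active, and at most $m/2$ indices $i$ occur in a fractional pair. We may therefore move the fractional weights along a line, preserving every sum $\sum_jp_{ij}$ and every active coordinate of $\sum_{i,j}p_{ij}z_{ij}$, until one more weight equals $0$ or $1$. Repeat this until no pair is fractional. A coordinate does not change while it is active, and changes by at most $2H'$ in total afterwards.

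In the general case, colour the variables with $2k+1$ colours so that no $Y_e$ involves two variables of the same colour. Fix the colour classes one after the other. The conditional expectation of $Y$, given the current class and the values already fixed, is a constant plus a sum of the form above, with $H'=kH$. Each class can thus be fixed so as to increase the conditional expectation by at most $2kH$ in every coordinate.
\end{proof}

\end{document}
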